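\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\bP}{\mathbf P}
\newcommand{\bH}{\mathbf H}
\newcommand{\mO}{\mathcal O}
\newcommand{\hO}{\hat{\mathcal O}}
\newcommand{\mX}{\mathcal X}
\newcommand{\mW}{\mathcal W}
\newcommand{\mL}{\mathcal L}
\newcommand{\mS}{\mathcal S}
\newcommand{\mC}{\mathcal C}
\newcommand{\mD}{\mathcal D}
\newcommand{\mE}{\mathcal E}
\newcommand{\mG}{\mathcal G}
\newcommand{\mH}{\mathcal H}
\newcommand{\mR}{\mathcal R}
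\newcommand{\mU}{\mathcal U}
\newcommand{\fu}{\mathfrak u}
\newcommand{\p}{\mathfrak p}
\newcommand{\ho}{\mathbin{\hat\otimes}}
\newcommand{\OB}{\mathcal O\mathbb B_{\mathrm{dR}}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fl}{\mathscr F\!l}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}

\begin{document}
\title{De Rham Implies Classical on Unitary Shimura Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We extend the classicality theorem of Pan and Jiang from $\GL_2$ to $U(2,1)$. Let $f$ be an overconvergent eigenform of cohomological weight and arbitrary slope on a Harris--Taylor Shimura surface, whose three-dimensional Galois representation $\rho_f$ is irreducible. We show that $f$ itself is classical if and only if $\rho_f$ is de Rham. The proof passes to the conjugate $p$-adic place, where the obstruction to classicality becomes a residue along a line in the flag variety.
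\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $F=EF^+$ be a CM field containing an imaginary quadratic field $E$, and let $G/\QQ$ be a unitary similitude group in three variables as in \cite[\S I.7]{HT}. Thus $G$ comes from a division algebra over $F$, and has signature $(1,2)$ at one real place of $F^+$ and $(0,3)$ at the others. Let $p$ be a prime split in $E$, and let $\tau:F\to\bar\QQ_p$ induce a place $v$ at which the division algebra splits. Fix a neat tame level $K^p$. Each compact open $K\subset G(\QQ_p)$ gives a smooth projective Shimura surface $X_K$ over $F$. Let $\TT^S$ be the unramified Hecke algebra over $\mathbb Z_p$ away from a finite set $S$ containing $p$ and the bad primes.

An irreducible algebraic representation $W$ of $G$ determines a vector bundle $\omega_W$, whose sections are the holomorphic forms contributing to $H^2(X_K,W)$. Let $M_W$ and $M_W^\dagger$ be the spaces of classical and of overconvergent sections of $\omega_W$, with arbitrary level at $p$ (Definition \ref{dfnForms}). Our main result is the following.

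\begin{thm}[Corollary \ref{corMain}]\label{thmMain}
Let $f\in M_W^\dagger$ be a $\TT^S$-eigenform whose Galois representation $\rho_f:\Gal_F\to\GL_3(\bar\QQ_p)$ is irreducible. Then $f$ comes from $M_W$ if and only if $\rho_f$ is de Rham at $v$.
\end{thm}

\begin{rmk}
The form $f$ need not be an eigenvector, or have finite slope, for any Hecke operator at $p$. There is no condition on $\bar\rho_f$ or on the field $F_v$.
\end{rmk}

\begin{rmk}
On modular curves this statement is \cite[Theorem 1.1]{Jia23}. It also follows from \cite{Pan1,Pan2}, and in finite slope it goes back to \cite{Kis}. Classicality of de Rham eigensystems has since been proved for unitary Shimura curves \cite{QS}, for some other unitary groups of rank two \cite{Mat}, and for Hilbert modular varieties in all regular weights \cite{Jia26a,Jia26b}. All of these concern two-dimensional Galois representations. In higher rank, the results I know assume small slope, as in \cite{BPS}, or finite slope together with crystallinity and Taylor--Wiles hypotheses, as in \cite{BHS}.

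In rank three, classicality of a form is a stronger assertion than classicality of its eigensystem. Indeed, \cite{HHS} constructs non-classical eigenforms with classical eigensystems on definite $U(3)$. Those forms are locally analytic along the full flag variety, whereas the weights in Theorem \ref{thmMain} are algebraic representations of a Levi subgroup.
\end{rmk}

The proof uses two $p$-adic analytifications of the same surface. Through $\tau$, the Hodge--Tate period map goes to a projective plane $\bP$, and $M_W^\dagger$ is a stalk at a rational point $\infty$. Write $W=H^0(\bP,\mL)$, and let $A_r\supset W$ be the space of sections of $\mL$ on the polydisc of radius $r$ about $\infty$. Let $\tilde H$ be completed cohomology in degree two, and let $\p$ be the Hecke ideal of $f$. We attach to $f$ a class in $(\tilde H[\p]\ho A_r)^K\ho\Cp$, which comes from $W$ only if $f$ is classical. So we need the following statement, in which $\bar\tau$ is the conjugate of $\tau$ and $a$ is the lowest Hodge degree of $W$ at $\bar\tau$.

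\begin{thm}[Theorem \ref{thmAlg}]
Suppose that the Galois representation of $\p$ is absolutely irreducible, and is de Rham at $\bar\tau$ with $a$ among its weights. Then $(\tilde H[\p]\ho A_r)^K=(\tilde H[\p]\otimes W)^K$.
\end{thm}

Completed cohomology does not depend on $\tau$, and we prove this theorem through $\bar\tau$. The period map now goes to the dual plane, where $\infty$ becomes a line $\bH$. Let $\mW$ be the filtered connection attached to $W$. The obstruction for a class of weight $a$ to come from $W$ is a residue in $H^1(\bH,\gr^a\mW)$. We identify this residue with the coefficient of $\log\chi$, for $\chi$ the cyclotomic character, in the arithmetic pro-\'etale cohomology near $\bH$. That coefficient also makes sense for de Rham period sheaves. The residue of a de Rham class therefore lifts to the de Rham cohomology of a connection $\mS_W\supset\mW$ of infinite rank, and we conclude by a vanishing theorem.

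\begin{thm}[Theorem \ref{thmVanish}]
We have $\HH^1(\bH,\Fil^a\dR(\mS_W))_\p=0$.
\end{thm}

For $\mW$ the vanishing comes from the cohomology of Igusa varieties. For $\mS_W/\mW$ it is the injectivity of a theta operator on forms of locally analytic weight.

\begin{rmk}[Comparison with earlier methods]
The computation of highest weight vectors on the flag variety follows \cite{Pan1,Jia23}. We do not compute the Fontaine operator; Proposition \ref{propRes} takes the place of its identification with a theta operator in \cite{Jia23}. Construction \ref{consEv} is a relative of the local lifts in \cite{Pan2} and of the maps in \cite{AI}. Proposition \ref{propHowe} adapts Howe's cup product \cite{How} and the Eichler--Shimura map of \cite{AIS}; see also \cite{Zha}. Proposition \ref{propT} is a uniform version of an argument of Boyer \cite{Boy19}.

I do not prove the analogous theorem in signature $(1,d)$ for $d\ge3$. There the vanishing is needed in degree $d-1$, and it no longer reduces to a statement about sections.
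\end{rmk}

\subsection{Organization}
Section \ref{secPre} fixes the setting and treats completed cohomology. Section \ref{secRes} constructs the residue map and states the vanishing theorem, which is proved in Section \ref{secVan}. Section \ref{secArith} deduces Theorem \ref{thmMain}.

\subsection{Notations and conventions}
Let $L\subset\bar\QQ_p$ be a finite extension of $\QQ_p$ that contains all conjugates of $F$ and splits $G$. We enlarge it when needed, and tensor products with $L$-vector spaces are over $L$. An embedding $\sigma:F\to L$ restricts a representation $V$ of $\Gal_F$ to $\Gal_L$. We say that $V$ has weight $j$ at $\sigma$ if $(V\otimes\Cp(j))^{\Gal_L}\ne0$, and is de Rham at $\sigma$ if $(V\otimes B_\dR)^{\Gal_L}$ has dimension $\dim V$. We write $\dR(-)$ for the de Rham complex, filtered so that $\Omega^1$ has degree one, and $\mH^i$ for cohomology sheaves. ``Rational'' points and lines are $F_v$-rational.

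\section{Prerequisites}\label{secPre}
Subsections \ref{ssSetup} and \ref{ssSen} recall the geometry of $X_K$ and geometric Sen theory. Subsection \ref{ssCC} produces one Hecke operator that removes all cohomology outside degree two.

\subsection{Setup}\label{ssSetup}
By Morita equivalence, the $v$-part and the $\bar v$-part of the universal abelian scheme give Cartier dual $p$-divisible groups $\mG$ and $\bar\mG$ of $\mO_{F_v}$-height three. Let $\St$ be the representation of $G_L$ whose local system is $V_p\mG\otimes_{F_v,\tau}L$. Then $G_L=\GL(\St)\times G'$, and we write $W=W_1\boxtimes W'$ accordingly.

Let $\bP$ be the plane of lines in $\St$ and fix a rational point $\infty$. Let $\bH\subset\bP^\vee$ be the line of lines through $\infty$. Choose rational affine coordinates $s_1,s_2$ centred at $\infty$, and put $\mU_r=\{|s_1|,|s_2|\le r\}$ for $r\in|p|^{\mathbb N}$. Let $\mL$ be the irreducible homogeneous quotient of $W\otimes\mO_\bP$, so that $H^0(\bP,\mL)=W$. Put
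\[C_r=H^0(\mU_r,\mO),\qquad A_r=H^0(\mU_r,\mL).\]
We always take $K$ small enough to preserve $\mU_r$.

Let $\lambda$ be the highest weight of $W_1$, and $\delta$ the half-sum of the positive roots. Comparing norms shows that, for a weight $\nu$ of $W_1$ and $\sigma\in S_3$,
\begin{equation}\label{eqKey}
\sigma\delta+\nu\in S_3(\lambda+\delta)\quad\Longrightarrow\quad\nu=\sigma\lambda .
\end{equation}
Hence $W\otimes\mO_\bP\to\mL$ identifies $\mL$, as a sheaf of $\mathfrak{gl}_3$-modules, with the summand having the infinitesimal character of $W$. In particular $W\otimes C_r\to A_r$ has a continuous $K$-equivariant section.

We will use the following known facts.

(F1) \cite[\S III.4]{HT}, \cite[\S1]{Boy19}. Consider a place of $F$ that lies over a prime split in $E$ and splits the division algebra. The surfaces have projective integral models there, with Drinfeld level structures, and these are smooth at maximal level. They carry a one-dimensional divisible module of height three, which is $\mG$ at $v$ and $\bar\mG$ at $\bar v$. In the geometric special fibre $\bar X$, the reduced locus $\bar X^{=h}$ where the connected part has height $h$ is smooth and affine of dimension $3-h$. At maximal level its closure is smooth. The complement of an affine open subset of a projective surface is connected. So at maximal level each component of $\bar X$ contains exactly one component of $\bar X^{=2}$, and meets $\bar X^{=3}$.

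(F2) \cite{Kot}, \cite[\S14.6, \S15.3]{Rog}. For a place $y$ of $F$ of degree one outside $S$, let $P_y\in\TT^S[X]$ be the cubic Hecke polynomial. Up to inversion and a common factor, its roots are the Satake parameters $\alpha_1,\alpha_2,\alpha_3$ of the factor $\GL_3(F_y)$. The cohomology $H^*(X_{K,\bar F},W)$ is a direct sum of terms attached to one-dimensional automorphic representations, and of terms $\Pi_f^{K^pK}\otimes\rho_\Pi$ in degree two. Here $\rho_\Pi$ has dimension three, and its Frobenius polynomials are the specializations of the $P_y$.

A Galois representation is \emph{associated} with an eigensystem if its Frobenius polynomials are given by the $P_y$. From now on $\p$ is the kernel of a homomorphism $\TT^S\otimes L\to L$ with an absolutely irreducible associated representation $\rho$.

\subsection{Automorphic sheaves and geometric Sen theory}\label{ssSen}
Let $\mX_K$ be the adic space over $L$ obtained from $X_K$ through $\tau$ or $\bar\tau$. Over $\Cp$ the tower has a perfectoid limit $\mX_\infty$ and a Hodge--Tate period map $\pi:\mX_\infty\to\Fl$ \cite[Theorem 4.1.1]{Sch15}, \cite[\S2]{CS}. Here $\Fl=\bP$ for $\tau$ and $\Fl=\bP^\vee$ for $\bar\tau$. A rank one point specializes to $\bar X^{=h}$ exactly when the smallest rational linear subspace of $\Fl$ containing its image has dimension $h-1$ \cite[Theorem B]{SW}.

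A \emph{level} is a pair $(K,L')$ with $L'/L$ finite; its group is $K\times\Gal_{L'}$. For a quasi-compact open $U\subset\Fl_{\Cp}$ and a small level, $\pi^{-1}(U)$ is the preimage of an open subset $U_{K,L'}\subset\mX_{K,L'}$. There is a basis of such $U$, stable under translation and under passing to rational subsets, for which $\pi^{-1}(U)$ is affinoid perfectoid, the $U_{K,L'}$ are affinoid, and functions of finite level are dense.

For a vector bundle $\mE$ of finite level, we also write $\mE$ for the sheaf $U\mapsto\varinjlim\mE(U_{K,L'})$ on $\Fl_{\Cp}$. For a pro-\'etale sheaf $\mathcal F$, let $\mR(\mathcal F)$ be the complex of sheaves
\[U\longmapsto\varinjlim_{K,L'}R\Gamma_{\text{pro\'et}}(U_{K,L'},\mathcal F).\]
This includes Galois cohomology. For the period sheaves below and $U$ in the basis, it is computed by continuous cochains of $K\times\Gal_{L'}$ with values in $\mathcal F(\pi^{-1}U)$. All these constructions are $\TT^S$-equivariant.

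Let $\mW$ be the filtered connection attached to $W$. The sheaf $W\otimes\hO$ has an increasing Hodge--Tate filtration with graded pieces $\gr^j\mW\otimes\hO(-j)$. Let $b$ be the highest Hodge degree of $\mW$ at $\tau$, and $a$ the lowest at $\bar\tau$.

\begin{dfn}\label{dfnForms}
At $\tau$, put $\omega_W=\gr^b\mW\otimes\Omega^2$ and $M_W=H^0(\bP,\omega_W)$. Let $M_W^\dagger$ be the stalk of $\omega_W$ at $\infty$.
\end{dfn}
As in \cite{Jia23}, this stalk consists of sections on strict neighbourhoods of the canonical part of the ordinary locus, at all levels.

Let $\fu^0$ be the bundle on $\Fl$ of nilpotent radicals of the stabilizers.

\begin{thm}[{\cite[\S3.3]{RCa}, \cite{RCb}}]\label{thmSen}
Let $\mathcal F$ be a $K$-equivariant orthonormalizable Banach sheaf on an open subset $U\subset\Fl$, with relatively locally analytic action. Let $\nu$ be the projection from the pro-\'etale to the \'etale site of $U_{K,\Cp}$. There are natural Galois equivariant isomorphisms
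\[R^i\nu_*\pi^*\mathcal F\cong\nu_*H^i(\fu^0,\pi^*\mathcal F).\]
\end{thm}
These come from comparing group cohomology and Lie algebra cohomology on toric charts, so they respect connecting homomorphisms. The theorem applies to equivariant vector bundles, to $C_r\ho\mO_{\Fl}$, and to extensions of these.

\subsection{Completed cohomology}\label{ssCC}
Put $\tilde H=(\varprojlim_n\varinjlim_KH^2(X_{K,\bar F},\mO_L/p^n))[1/p]$. For $y$ as in (F2), of norm $q$, put
\[\Delta_y=\prod_{i\ne j}(\alpha_i/\alpha_j-q)\in\TT^S.\]

\begin{lem}
There is a $y$ with $\Delta_y\notin\p$.
\end{lem}
\begin{proof}
The Zariski closure of the image of $\rho\oplus\chi$ is reductive, so its centre surjects onto $\mathbb G_m$ under $\chi$. The centre acts on $\rho$ by scalars. Thus the regular function $\prod_{i\ne j}(\alpha_i/\alpha_j-\chi)$, formed with the eigenvalues of $\rho$, is not identically zero. Now apply Chebotarev's theorem.
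\end{proof}

Fix such a $y$, and put $c=|\GL_3(\mathbb F_q)|$ and $T=c^2\Delta_y$. We call a Hecke module \emph{negligible} if each element is killed by a power of $T$. The operator $T$ kills one-dimensional automorphic representations.

\begin{prop}\label{propT}
For every $K$, every finite smooth $\mO_L[K]$-module $\Lambda$ and every $i\ne2$, the operator $T$ kills $H^i(X_{K,\bar F},\Lambda)$.
\end{prop}
\begin{proof}
As $T$ is self-adjoint, Poincar\'e duality reduces us to $i\le1$. The case $i=0$ holds because $\mathrm{SL}_3(F_y)$ acts trivially on connected components.

Let $\bar X_m$ be the special fibre at $y$ with Drinfeld level $m$. By (F1) and Artin vanishing, $H^1_c(\bar X_m^{=1},\Lambda)=0$. So the smooth $\GL_3(F_y)$-module $\varinjlim_mH^1(\bar X_m,\Lambda)$ embeds in a quotient of $I=\varinjlim_mH^1_c(\bar X^{=2}_m,\Lambda)$. The module $I$ is parabolically induced from a representation of $\GL_2(F_y)\times F_y^\times$ that is trivial on $\mathrm{SL}_2(F_y)$ \cite[\S IV.2]{HT}, \cite[\S\S1,3]{Boy19}. By the Satake transform, $\Delta_y$ kills the spherical vectors of $I$.

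By good reduction, a class $\eta\in H^1(X_{K,\bar F},\Lambda)$ comes from $\bar X_0$, and gives a spherical vector in that quotient of $I$. Since $q$ is prime to $p$, averaging shows that $c$ times this vector lifts to a spherical vector of $I$. The specialization map is $\GL_3(F_y)$-equivariant, so $c\Delta_y\eta$ dies on the generic fibre at some level $m$. Taking the trace gives $T\eta=0$.
\end{proof}

\begin{cor}\label{corCC}
(1) Let $B$ be a Banach representation of $K$, respectively of $K\times\Gal_L$. The map $H^2(X_{K,\bar F},B)\to(\tilde H\ho B)^K$, respectively $H^2(X_{K,L},B)\to(\tilde H\ho B)^{K\times\Gal_L}$, has negligible kernel and cokernel.

(2) The algebra $L[\Gal_F]$ acts on $\tilde H[\p]$ through $\mathrm{End}_L(\rho)$.
\end{cor}
\begin{proof}
(1) Choose a stable lattice in $B$, and apply the Hochschild--Serre spectral sequence of the tower modulo $p^n$. By Proposition \ref{propT} the error terms are killed by a power of $T$ independent of $n$, so we may pass to the limit.

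(2) Polynomial functions are dense in $C^0(K,\mO_L)$. So the reduction modulo $p^n$ of an integral class $\eta\in\tilde H$ comes from $H^2(X_{K,\bar F},\Lambda/p^n)$, for a lattice $\Lambda$ in an algebraic representation. Its multiple by $T$ lifts to $H^2(X_{K,\bar F},\Lambda)$, as $T$ kills $H^3$. By (F2), $T^2\tilde H$ lies in the closure $\tilde H'$ of a sum of copies of the $\rho_\Pi$. In particular $\tilde H[\p]\subset\tilde H'$.

For $g\in\Gal_F$, the scalars $\mathrm{tr}\,\rho_\Pi(g)$ define an operator on $\tilde H'$. Indeed, approximating $g$ by Frobenius elements exhibits it as a pointwise limit of uniformly bounded Hecke operators. It acts on $\tilde H[\p]$ by $\mathrm{tr}\,\rho(g)$. By continuity, every element of $L[\Gal_F]$ satisfies on $\tilde H'$ the Cayley--Hamilton identity defined by these traces. The Cayley--Hamilton quotient of $L[\Gal_F]$ for $\mathrm{tr}\,\rho$ is $\mathrm{End}_L(\rho)$ \cite[Theorem 2.22]{Che}.
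\end{proof}

\section{The residue map}\label{secRes}
In this section and the next we work at $\bar\tau$. Subsection \ref{ssHT} computes the cohomology of $W\otimes C_r$ in weight $a$. Subsection \ref{ssS} defines $\mS_W$ and states the vanishing theorem, and Subsection \ref{ssRes} relates the two. We put $\omega_0=\gr^a\mW$ and write $i:\bH\to\bP^\vee$ for the inclusion.

\subsection{The lowest Hodge--Tate weight}\label{ssHT}
Let $\mD$ be the filtered connection attached to $\St(-1)$, that is, the $\bar\tau$-part of $H^1_\dR(\bar\mG)$. Then $\gr^0\mD$ has rank two, $\Fil^1\mD$ has rank one, and the Hodge--Tate sequence reads
\begin{equation}\label{eqHT}
0\to\gr^0\mD\otimes\hO\to\St(-1)\otimes\hO\to\Fil^1\mD\otimes\hO(-1)\to0 .
\end{equation}
Let $Z\subset\bP^\vee\times\bP$ be the universal line. Over $\mX_\infty$, the sequence \eqref{eqHT} identifies $Z$ with $\mathbb P(\gr^0\mD)$. It also gives
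\begin{equation}\label{eqNormal}
\mO_Z(Z)\cong N\otimes\hO(-1),
\end{equation}
where $N$ is a line bundle of finite level on $\mathbb P(\gr^0\mD)$.

Locally on $\bP^\vee$, let $z$ be an equation of $Z$ that is affine linear in $s_1,s_2$. Near $\bH$, after possibly exchanging $s_1$ and $s_2$, we can take $z=s_2-x_1s_1-x_0$, where $|x_1|\le1$ and $\bH=\{x_0=0\}$. Where $|x_0|\le r$, the intersection $Z\cap\mU_r$ is a family of discs. It descends to a family of discs $Y_r\subset\mathbb P(\gr^0\mD)$ of finite level, as one sees by approximating a frame of $\gr^0\mD\otimes\hO$ by a frame of finite level.

For $g$ in the group of a small level, $g(z)/z$ is a unit close to $1$. The cocycle $\log(g(z)/z)$ defines a section
\[[z]\quad\text{of}\quad\varinjlim_r\mH^1\mR(C_r\ho\hO).\]
After shrinking $r$ and the level, any unit is the product of a unit of finite level and a unit close to $1$. So $[z]$ does not depend on the choice of $z$, and it vanishes outside $\bH$.

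\begin{prop}\label{propHT}
The complex $\mR_a=\varinjlim_r\mR(W\otimes C_r\ho\hO(a))$ has cohomology sheaves
\[\mH^0=\omega_0,\qquad\mH^1=\omega_0\cdot\log\chi\ \oplus\ i_*i^{-1}\omega_0\cdot[z],\qquad\mH^2\cong i_*i^{-1}\omega_0,\]
and no others. The map $\omega_0\to\mR_a$ factors through $\mR(W\otimes\hO(a))$.
\end{prop}
\begin{proof}
We compute $H^*(\fu^0,C_r\ho\hO)$ near a point $x$, ignoring classes that die when $r$ is decreased. The fibre of $\fu^0$ is the Lie algebra of translations of the affine plane $\bP\setminus Z$. If $x\notin\bH$, then $Z$ misses $\mU_r$ for small $r$. The Chevalley--Eilenberg complex is then the de Rham complex of a polydisc, and only $H^0=\hO$ remains.

If $x\in\bH$, use the coordinates $s=s_1$ and $z$ on $\mU_r$. Then $\fu^0$ is spanned by $z\partial_s$ and $z(s\partial_s+z\partial_z)$, and the complex is
\[\mO\xrightarrow{d}z^{-1}\Omega^1(\log Z)\xrightarrow{d}z^{-2}\Omega^2(\log Z).\]
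The subcomplex $\Omega^\bullet(\log Z)$ contributes $\hO$ and $\hO\,dz/z$, by termwise integration on a smaller polydisc. The quotient has cohomology $\mO_Z(Z)$ in degree one and $\Omega^1_Z(2Z)$ in degree two.

Apply Theorem \ref{thmSen} and \eqref{eqNormal}. In the colimit, the sheaves $R^j\nu_*(C_r\ho\hO)$ are built from the following pieces. In degree zero there is $\mO\ho\Cp$. Along $\bH$ there are also a copy of $\mO\ho\Cp$ in degree one, and sheaves $\mE_j\ho\Cp(-j)$ in degrees $j=1,2$, with $\mE_j$ the sections of a line bundle on $Y_r$. The copy in degree one is generated by $[z]$, because in the extension defined by our cocycle $\fu^0$ acts through $dz/z$. All these sheaves are acyclic on small affinoids.

The computation is unchanged by completed tensor product with $C^0(\Gal_{L'}^n,L)$, so we may use the Hochschild--Serre spectral sequence. By Tate's theorem, $\Cp(j)$ is Galois acyclic for $j\ne0$, and the cohomology of $\Cp$ is spanned by $1$ and $\log\chi$. Hence $\varinjlim_r\mR(C_r\ho\hO(-j))$ vanishes for $j>0$. For $j=0$ its cohomology is the exterior algebra over $\mO$ on $\log\chi$ outside $\bH$, and on $\log\chi$ and $[z]$ along $\bH$.

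Finally, $W\otimes\hO(a)$ contains $\omega_0\otimes\hO$, and the quotient is filtered by the sheaves $\gr^{a+j}\mW\otimes\hO(-j)$ with $j>0$.
\end{proof}

\begin{lem}\label{lemHartogs}
The modules $H^1(\bP^\vee,\omega_0)$ and $H^0(\bH,\omega_0)$ are negligible.
\end{lem}
\begin{proof}
We have $H^j(\bP^\vee,\omega_0)=\varinjlim\gr^aH^j_\dR(\mX_{K,L'},\mW)$, which is negligible for $j\le1$ by (F2). It remains to extend to $\bP^\vee$ any section defined near $\bH$. Such a section is defined outside a closed polydisc $B\subset\bP^\vee\setminus\bH$ centred at a rational point. Let $B'$ be a larger one. An element of $\GL_3(F_v)$ moves $B'$ into any given neighbourhood of its centre. So at a small level $B_{K,L'}\subset B'_{K,L'}$ are smooth affinoid surfaces, and the first is relatively compact in the second, as $\mX_K$ is proper. A vector bundle on a smooth affinoid dagger surface has no compactly supported cohomology in degrees $0$ and $1$ \cite[\S4]{GK}. Hence the section extends.
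\end{proof}

\subsection{The connection $\mS_W$}\label{ssS}
Projection from the point $\Fil^1\mD$ makes its complement in $\mathbb P(\mD)$ a bundle of affine lines over $\mathbb P(\gr^0\mD)$. Twisting $\mL$ by the de Rham torsor gives a quotient $\mL_\dR$ of $\mW\otimes\mO$ on $\mathbb P(\mD)$.

\begin{dfn}
Let $\mS_W$ be the sheaf on $\bH$ of those sections of $\mL_\dR$ over the preimage of $Y_r$ that are polynomial along the affine lines. Here we take the colimit over $r$ and over all levels. We write $\mS$ for $\mS_W$ when $W$ is trivial.
\end{dfn}

Choose a frame $\epsilon_1,\epsilon_2,\epsilon_3$ of $\mD$ with $\epsilon_3\in\Fil^1$, and write points of $\mathbb P(\mD)$ as $\epsilon_1+w\epsilon_2+\zeta\epsilon_3$. Then $\mS=\mC[\zeta]$ with $\mC=\varinjlim\mO(Y_r)$. Let $\Fil^{-j}\mS$ consist of the polynomials of degree at most $j$, and give $\mS_W$ the filtration induced from $\mW\otimes\mS$. For fixed $r$, each step of the filtration is locally an orthonormalizable Banach $\mO$-module.

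The connection on the de Rham torsor gives an integrable connection on $\mS_W$ satisfying Griffiths transversality. In a frame, it is obtained by letting the connection form act through the action of the Lie algebra on sections of $\mL$. The sections defined on all of $\mathbb P(\mD)$ form a strict filtered subconnection $\mW\subset\mS_W$.

\begin{thm}\label{thmVanish}
The module $\HH^1(\bH,\Fil^a\dR(\mS_W))$ is negligible.
\end{thm}
The proof occupies Section \ref{secVan}.

\subsection{The coefficient of $\log\chi$}\label{ssRes}
Let $\DD^\bullet$ be the complex with terms
\[\DD^j=\mS_W\ho_\mO(\OB/\Fil^{3-j})\otimes_\mO\Omega^j,\]
with the tensor product connection and filtration. The completed tensor products are formed on the Banach pieces, before taking colimits.

\begin{lem}\label{lemRes}
For every $m$, the classes $1$ and $\log\chi$ give a quasi-isomorphism on $\bH$
\[\Fil^m\dR(\mS_W)\oplus\Fil^m\dR(\mS_W)[-1]\longrightarrow\mR(\Fil^m\DD^\bullet).\]
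\end{lem}
\begin{proof}
The term $\Fil^m\DD^j$ has a finite filtration with graded pieces $\Fil^{m-j-l}\mS_W\ho\gr^l\OB\otimes\Omega^j$. By \cite[Proposition 6.16]{Sch13}, on a small affinoid over $L'$ the sheaf $\gr^l\OB$ has no cohomology for $l\ne0$, and has cohomology $\mO\oplus\mO\log\chi$ for $l=0$.

These statements say that certain complexes of countable unions of Banach spaces are exact. By Baire's theorem and the open mapping theorem, the cocycles in one Banach piece then have uniformly bounded primitives in a larger piece. So exactness survives completed tensor product with an orthonormalizable Banach space.
\end{proof}

Let $\res:\mR(\Fil^m\DD^\bullet)\to\Fil^m\dR(\mS_W)[-1]$ be the projection to the second summand. It is compatible with varying $m$, so it is also defined on graded pieces.

\begin{construction}\label{consEv}
The de Rham comparison isomorphism gives a horizontal filtered map
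\[\gamma:\mD\to\St(-1)\otimes\OB^+,\]
which reduces modulo $\Fil^1$ to the first map of \eqref{eqHT} \cite[\S2.2]{CS}. Consider the point $\gamma(\epsilon_1+w\epsilon_2+\zeta\epsilon_3)$ of $\bP$ with values in the Banach algebra
\[\bigoplus_{0\le j<n}\zeta^j\,\mO(Y_r)\ho_\mO(\Fil^j\OB^+/\Fil^n).\]
Modulo a nilpotent ideal it is the tautological point of $Z\cap\mU_r$. Power-boundedness is unaffected by nilpotent thickenings of Banach algebras, so elements of $C_r$ can be evaluated at this point.

The evaluation map is independent of the frame, and is equivariant for the group of the level. It is horizontal, since the $s_j\circ\gamma$ are ratios of horizontal linear forms. Take $n$ large, multiply by the comparison map $W\to\Fil^0(\mW\otimes\OB)$, and project from $\mW\otimes\mS$ to $\mS_W$. We obtain a map of complexes
\[\mathrm{ev}:W\otimes C_r\otimes t^aB_\dR^+\longrightarrow\Fil^a\DD^\bullet .\]
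Its reduction modulo $\Fil^{a+1}$ factors through a map $\overline{\mathrm{ev}}:W\otimes C_r\ho\hO(a)\to\gr^a\DD^\bullet$.
\end{construction}

\begin{prop}\label{propRes}
On $\mH^1$, the map $\res\circ\,\overline{\mathrm{ev}}:i^{-1}\mR_a\to\gr^a\dR(\mS_W)[-1]$ sends $\varphi\cdot[z]$ to $\varphi$, for every local section $\varphi$ of $\omega_0$.
\end{prop}
\begin{proof}
The image lies in $\mH^0(\gr^a\dR(\mS_W))\subset\gr^a\mS_W$. So it can be computed after the projection $\gr^a\DD^\bullet\to\gr^a\mS_W\ho\gr^0\OB$. Composed with this projection, $\overline{\mathrm{ev}}$ sends $\varphi\otimes u$ to $\varphi\cdot u|_Z$.

The restriction of $g(z)/z$ to $Z$ is $g(\bar z)/\bar z$, where $\bar z$ is the generator of the conormal bundle defined by $z$. By \eqref{eqNormal} and density, locally $\bar z=e\cdot n_0\cdot t$. Here $n_0$ is a generator of $N^\vee$ of finite level, $t$ is a basis of $\mathbb Z_p(1)$, and $e$ is a unit close to $1$. Therefore
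\[\log(g(z)/z)|_Z=\log\chi(g)+(g-1)\log e,\]
and the coefficient of $\log\chi$ is $1$.
\end{proof}

\section{Proof of the vanishing theorem}\label{secVan}
Put $\bar\mS_W=\mS_W/\mW$. Subsection \ref{ssU} reduces $\dR(\bar\mS_W)$ to a theta operator, and Subsection \ref{ssIg} treats $\dR(\mW)$. Subsection \ref{ssEnd} shows that the theta operator is injective and completes the proof.

\subsection{Computation of $\fu$-cohomology}\label{ssU}
This subsection is algebraic. The factor $W'$ plays no part in it, so we take $W=W_1$. Let $(u_1:u_2:u_3)=(1:w:\zeta)$ be coordinates on $\mathbb P^2$. Let $\fu\subset\mathfrak{gl}_3$ be spanned by $e_j=u_3\,\partial/\partial u_j$ for $j=1,2$, and put $\mathfrak m=\mathfrak{gl}_2\times\mathfrak{gl}_1$.

Let $\mC$ be any $L[w,\partial_w]$-module on which $\partial_w$ is surjective, with kernel $\mC_0$. Write $\mC(m)=u_1^m\mC$, with its action of $\mathfrak{sl}_2$. Put
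\[\Sigma_W=H^0(\{u_1\ne0\},\mL)\otimes_{L[w,\zeta]}\mC[\zeta],\qquad\bar\Sigma_W=\Sigma_W/(W\otimes\mC_0),\]
and omit the index when $W$ is trivial. These $\mathfrak{gl}_3$-modules are graded by Hodge degree, with $\zeta$ in degree $-1$. We identify $\fu^\vee$ with the span of $du_1,du_2$, placed in degree one.

The stalks of $\varinjlim\mO(Y_r)$ are examples of such $\mC$. For these, the Kodaira--Spencer isomorphism identifies $\gr\dR(\bar\mS_W)$ with the Chevalley--Eilenberg complex $\bar\Sigma_W\otimes\wedge^\bullet\fu^\vee$.

\begin{lem}\label{lemU}
There are integers $a=d_0<d_1<d_2$ such that, with $n=d_1-d_0+1$ and $k=d_2-d_1$,
\[H^0(\fu,\bar\Sigma_W)=0,\quad H^1(\fu,\bar\Sigma_W)=(W^\fu\otimes\mC_0)\oplus\mC(-n-k),\quad H^2(\fu,\bar\Sigma_W)=\mC(-n).\]
The three terms have degrees $d_0,d_1,d_2$. The isomorphisms are functorial in $\mC$, and are $\mathfrak m$-equivariant up to characters on the last two terms.
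\end{lem}
\begin{proof}
Let $W$ be trivial first. The differential of $\Sigma\otimes\wedge^\bullet\fu^\vee$ is $u_3d$, where $d$ is the de Rham differential in $u_1,u_2$. The part of degree $j$ is the complex of forms that are homogeneous of degree $j$, with the $i$-forms for $i<j$ removed. By Euler's formula the untruncated complex is acyclic for $j\ne0$. So the cohomology consists of $\mC_0$ and $\mC_0\,du_1/u_1$ for $j=0$, of $H^1=\mC(1)$ for $j=1$, and of $H^2=\mC(0)$ for $j=2$. The cohomology $\wedge^j\fu^\vee\otimes\mC_0$ of the constants injects into it. For $j=1$ and $j=2$, the operators $\partial_w^2$ and $\partial_w$ identify the quotients with $\mC(-3)$ and $\mC(-2)$.

In general, $\bar\Sigma_W$ is the summand of $W\otimes\bar\Sigma$ with the infinitesimal character of $W$. By the Casselman--Osborne theorem \cite{CO}, its cohomology is the part of $H^*(\fu,W\otimes\bar\Sigma)$ whose infinitesimal character for $\mathfrak m$ lies in $S_3(\lambda+\delta)$. Filtering $W$ gives a spectral sequence that starts from $W\otimes H^*(\fu,\bar\Sigma)$.

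The three modules found above have parameters $\sigma\delta$ for three permutations $\sigma$. The tensor product of each with $W$ is an iterated extension of modules of the same kind, finite-dimensional or of type $\mC(m)$, with parameters among the $\sigma\delta+\nu$. By \eqref{eqKey}, one term survives for each $\sigma$, with parameter $\sigma(\lambda+\delta)$. Its degree is the last coordinate of the parameter, up to a fixed sign and shift, and its $\mathfrak{sl}_2$-parameter is the difference of the other two coordinates. The three degrees are distinct, so the spectral sequence degenerates. As $\mC(m)$ has $\mathfrak{sl}_2$-parameter $m+1$, we get the stated terms.
\end{proof}

\begin{lem}\label{lemTheta}
Let $\mC=\Cp[[w]]$. Give $\bar\Sigma_W[[t_1,t_2]]\otimes\wedge^\bullet\fu^\vee$ the differential $\sum_j(e_j+\partial_{t_j})\,du_j$. If a $1$-cocycle has all its components in degrees $\ge d_1$, then its leading term $\psi\in\mC(-n-k)[[t_1,t_2]]$ satisfies
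\[(\partial_{t_1}+w\,\partial_{t_2})^k\psi=0 .\]
\end{lem}
\begin{proof}
First replace the $\partial_{t_j}$ by indeterminates $\xi_j$. The operator $\sum\xi_j\,du_j$ raises the degree by one. In the spectral sequence of the filtration by degree, the differential from degree $d_1$ to degree $d_2$ is thus an $\mathfrak{sl}_2$-equivariant map
\[\theta:\mC(-n-k)\to\mC(-n)\otimes\mathrm{Sym}^k\langle\xi_1,\xi_2\rangle .\]
The corresponding differential for any commuting operators $\xi_1,\xi_2$ is obtained from $\theta$ by substitution. So it suffices to show that $\theta$ is a nonzero multiple of $(\xi_1+w\xi_2)^k$.

The target is filtered by the $\mC(-n-k+2j)$ for $0\le j\le k$. Since $n\ge2$, only the submodule $j=0$ has the Casimir eigenvalue of the source. This submodule consists of the multiples of $(\xi_1+w\xi_2)^k$. For $m<0$, an endomorphism of $\mC(m)$ preserves $w^j\mC$, which is the image of $(w^2\partial_w-mw)^j$. It also commutes with $\partial_w$ and $w\partial_w$, so it is a scalar. Hence $\theta=\kappa(\xi_1+w\xi_2)^k$ for a constant $\kappa$.

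Suppose $\kappa=0$, and specialize to $\xi=(1,0)$. By Lemma \ref{lemU}, the $H^2$ of the specialized complex is the quotient of $\mC(-n)$ by a finite-dimensional space, so it is nonzero. But it equals $\bar\Sigma_W/((e_1+1)\bar\Sigma_W+e_2\bar\Sigma_W)$. The analogous quotient of $\Sigma$ vanishes, because $e_1\Sigma\subset\zeta\Sigma=e_2\Sigma$. It then vanishes for the iterated extension $W\otimes\Sigma$ of copies of $\Sigma$, and for its quotient $\bar\Sigma_W$. This is a contradiction.
\end{proof}

\subsection{Overconvergent de Rham cohomology}\label{ssIg}
Let $\Fl_1\subset\bP^\vee$ be the set of rational points, and $\Fl_2$ the union of the rational lines. Both are closed. At finite level they correspond to the closures of the tubes of $\bar X^{=1}$ and of $\bar X\setminus\bar X^{=3}$, so cohomology on them is overconvergent cohomology. Below, $H_c$ denotes the cohomology of the extension by zero across $\Fl_1$.

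Let $K_0(y^m)\subset\GL_3(\mO_{F_y})$ be the group of matrices that are upper triangular modulo $y^m$. Imposing this level does not change the set of connected components of $X_{K,\bar F}$.

\begin{lem}\label{lemGrowth}
Let $\Pi$ be a smooth representation of $\GL_3(F_y)$ in characteristic zero. If $\dim\Pi^{K_0(y^m)}$ is bounded in $m$, then $T$ is nilpotent on the spherical vectors of $\Pi$.
\end{lem}
\begin{proof}
Otherwise, after extending scalars, $\Pi$ has an irreducible spherical subquotient with $\alpha_i/\alpha_j\ne q$ for all $i\ne j$. This is a full principal series, and its $K_0(y^m)$-invariants have unbounded dimension.
\end{proof}

\begin{prop}\label{propIg}
We have $H^0_c(\bH\setminus\Fl_1,\mO)=0$, and $\HH^1(\bH,\dR(\mW))$ is negligible.
\end{prop}
\begin{proof}
Distinct rational lines meet in a rational point. So $K\bH\setminus\Fl_1$ is open and closed in $\Fl_2\setminus\Fl_1$. Shrinking $K$, we see that compactly supported cohomology on $\bH\setminus\Fl_1$ is a quotient of that on $\Fl_2\setminus\Fl_1$. As $\Fl_1$ is profinite, cohomology on $\bH\cap\Fl_1$ is a quotient of that on $\Fl_1$. It therefore suffices to treat these two strata. We do so at a fixed principal level $K$, over a large field $L'$.

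\emph{The stratum $\Fl_2\setminus\Fl_1$.} Let $\phi:\mX_K\to\mX_0$ be the finite \'etale projection to maximal level, and work on one component of $\mX_0$. For a vector bundle $\mE$ on $\mX_0$, write $N^j(\mE)$ for its compactly supported cohomology on the stratum.

Fix $\bar x\in\bar X^{=2}$. Cover $\bar X\setminus\bar X^{=3}$ by affine open subsets containing $\bar x$, on each of which $\bar X^{=2}$ has an equation $\bar h$. Let $R$ be the dagger algebra of the tube of one of them, and put $R_h=R\langle1/h\rangle^\dagger$ for a lift $h$ of $\bar h$. Over this tube our cohomology is computed by $\mE\otimes[R\to R_h]$. As $R\to R_h$ is injective, Mayer--Vietoris gives
\[N^0(\mE)=0,\qquad N^1(\mE)\subset\bigoplus\mE\otimes R_h/R .\]
Taking $\mE=\phi_*\mO$ proves the first assertion. It also follows that the first de Rham cohomology of the stratum is the space of horizontal elements in $N^1(\phi_*\mW)$.

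Choose coordinates $(h,h')$ on the residue bidisc of $\bar x$, and let $B$ be the open disc $h'=0$. Put $\mathscr R^+=\mO(B)$, and let $\mathscr R$ be the Robba ring of $B$. We claim that expansion in $h'$ gives an injection
\begin{equation}\label{eqPolar}
R_h/R\hookrightarrow(\mathscr R/\mathscr R^+)[[h']].
\end{equation}
The analogue for $p$-adic completions can be checked on the special fibre, where it holds because $\bar X^{=2}$ is irreducible. It remains to see that $R_h\cap\hat R=R$. By Noether normalization, $R$ is finite projective over an algebra $L'\langle g_1,g_2\rangle^\dagger$ with $\bar h$ dividing $\bar g_1$. This reduces the equality to the case of Laurent series in $g_1$, where it is clear.

If a horizontal element vanishes on $B$, then differentiating in $h'$ shows that it vanishes to all orders along $B$. It is then zero, by \eqref{eqPolar}. So the horizontal elements inject into the kernel of $\nabla$ on $\phi_*\mW|_B\otimes\mathscr R/\mathscr R^+$. This kernel is finite-dimensional. Indeed, $\mW$ is a trivial connection on $B$, and $\phi^{-1}(B)$ is a finite union of formal fibres of a smooth affinoid curve, which have finitely many ends and finite-dimensional de Rham cohomology \cite{Col}.

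Adding level at $y$ gives a finite \'etale cover of the integral model, to which $B$ lifts. So the dimension per component is bounded independently of that level, and Lemma \ref{lemGrowth} applies.

\emph{The stratum $\Fl_1$.} Let $\varpi$ be a uniformizer of $F_{\bar v}$. Over the ordinary locus, a structure of level $\varpi^m$ on $\bar\mG$ amounts to trivializations of the connected and \'etale parts and a splitting. In Serre--Tate coordinates, the splitting is the cover given by multiplication by $\varpi^m$. Hence the ordinary locus of $\mX_{K,L'}$ has a smooth affine formal model. Up to universal homeomorphism, its special fibre is a disjoint union of Igusa varieties. Our group is the first rigid cohomology of this special fibre with coefficients in $\mW$ \cite[\S5]{GK}.

The groups that change the trivialization of the connected part and the similitude factor act freely on the set of connected components, through $G/G^{\mathrm{der}}$. These two covers therefore only twist the Hecke action by characters, which does not affect $T$. So we may consider instead an Igusa variety $I$ of the first kind. Its closure $\bar I$ in the Drinfeld model is smooth and projective \cite{Man}, and there is an exact sequence
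\[H^1_{\mathrm{rig}}(\bar I,\mW)\to H^1_{\mathrm{rig}}(I,\mW)\to H^2_{\bar I\setminus I,\mathrm{rig}}(\bar I,\mW).\]

By purity, the last term has dimension at most $\dim W$ times the number of irreducible components of $\bar I\setminus I$. By (F1) this number is bounded at the levels $K_0(y^m)$. So the last term is negligible, by Lemma \ref{lemGrowth}.

The first term is cut out by an algebraic projector from the crystalline cohomology of a power of the abelian scheme over $\bar I$ \cite[\S III.2]{HT}. By \cite[Theorem 2]{KM}, $T$ has the same characteristic polynomial on it as on its $\ell$-adic counterpart. In the $\ell$-adic cohomology of $\bar I$, only non-tempered automorphic representations occur outside degree two (\cite{Boy10}; see \cite[\S3]{Boy19}). For our $G$ these are one-dimensional, so $T$ is nilpotent on the first term.
\end{proof}

\subsection{Proof of Theorem \ref{thmVanish}}\label{ssEnd}
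\begin{prop}\label{propInj}
The sheaf $\mH^1(\Fil^{a+1}\dR(\bar\mS_W))$ has no nonzero section over $\bH$.
\end{prop}
\begin{proof}
By Lemma \ref{lemU}, a section is determined by its leading term $\psi$ in degree $d_1$. This is a section, over some $Y_r$ near $\bH$, of $\mW'$ tensored with a line bundle of fibre degree $-n-k$. Here $\mW'$ is the connection attached to $W'$.

Let $x\in\bH$ be a rational point. Take $r$ and the level so small that our section is represented by a cocycle near $x$. Let $Y$ be a component of the ordinary locus of $\mX_{K,\Cp}$ lying in the image of $\pi^{-1}(x)$. We show that $\psi$ vanishes over $Y$.

Let $Y_\infty\to Y$ be a component of the Igusa tower, which trivializes the graded pieces of the slope filtration of the universal $p$-divisible group. Over $Y_\infty$, the \'etale part of $\bar\mG$ gives horizontal sections $\epsilon_1,\epsilon_2$ of $\mD$, and the connected part gives a generator $\epsilon_3$ of $\Fil^1\mD$. The map $\gamma$ sends $\epsilon_1,\epsilon_2$ to rational vectors. So in this frame $Y_r$ is a constant disc $B$, which we may centre at $w=0$. The slope filtration also filters $\mW'$, with graded pieces that are trivial connections on $Y_\infty$.

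Each residue disc of $Y_\infty$ is the generic fibre of the square of a Lubin--Tate group, by Serre--Tate theory. Write $\nabla\epsilon_3=\epsilon_1\eta_1+\epsilon_2\eta_2$. The forms $\eta_j$ are additive in the extension class, and by Kodaira--Spencer they are a basis of the invariant differentials; see \cite{Kat} for the case of $\QQ_p$. Let $\partial_1,\partial_2$ be the dual derivations. In formal coordinates with $dt_j=-\eta_j$, and in a horizontal frame of $\mW'$, the de Rham complex takes the form in Lemma \ref{lemTheta}. Hence
\[(\nabla_{\partial_1}+w\nabla_{\partial_2})^k\psi=0 .\]
Suppose that $\psi\ne0$ over $Y$, and replace it by its leading term for the filtration of $\mW'$. Its coordinates are then bounded functions on $Y_\infty\times B$ killed by $(\partial_1+w\partial_2)^k$.

By $p$-adic Fourier theory \cite{ST}, functions on a residue disc are locally $F_{\bar v}$-analytic distributions on $\mO_{F_{\bar v}}^2$. The $\partial_j$ act by multiplication by two independent linear forms $\xi_j$. For $w_0$ in a dense subset of $B(\Cp)$, the form $\xi_1+w_0\xi_2$ vanishes on $\mO_{F_{\bar v}}^2$ only at the origin. Then $\psi(w_0)$ is supported at the origin, so it is an entire function of the two Lubin--Tate logarithms. Being bounded, it is constant.

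Thus $\psi$ is constant along a residue disc. It is then constant along $Y_\infty$, whose special fibre is irreducible. Since $\psi$ descends to $Y$, its coordinates span a nonzero finite-dimensional subspace of $H^0(B,\mO(-n-k))$ stable under the monodromy of $\bar\mG^{\text{\'et}}$. This monodromy is open in $\GL_2(\mO_{F_{\bar v}})$, because at maximal level it is already the whole group near a point of $\bar X^{=3}$ \cite{Str}. But $H^0(B,\mO(-n-k))$ has no nonzero finite-dimensional $\mathfrak{sl}_2$-submodule. So $\psi$ vanishes over $Y$.

Now let $U_{K,L'}$ be the domain of $\psi$, with $U\supset\bH$. By the identity theorem, $\psi$ vanishes over each component of $U_{K,L'}$ that meets the image of $\pi^{-1}(\bH\cap\Fl_1)$. The characteristic function of the remaining components defines an element of $H^0_c(\bH\setminus\Fl_1,\mO)$, which is zero by Proposition \ref{propIg}. Hence $\psi$ vanishes near $\bH$.
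\end{proof}

\begin{proof}[Proof of Theorem \ref{thmVanish}]
There is an exact sequence
\[0\to\dR(\mW)\to\Fil^a\dR(\mS_W)\to\Fil^a\dR(\bar\mS_W)\to0 .\]
The first complex has negligible $\HH^1$ by Proposition \ref{propIg}. By Lemma \ref{lemU} the last has $\mH^0=0$, so its $\HH^1$ is $H^0(\bH,\mH^1)$. By Proposition \ref{propInj} and Lemma \ref{lemU}, this group injects into
\[H^0(\bH,\mH^1(\gr^a\dR(\bar\mS_W)))=H^0(\bH,\omega_0),\]
which is negligible by Lemma \ref{lemHartogs}.
\end{proof}

\section{Arithmetic consequences}\label{secArith}
We first prove the statement about completed cohomology, still working at $\bar\tau$. We then return to $\tau$ and to overconvergent forms.

\begin{thm}\label{thmAlg}
Suppose that $\rho$ is de Rham at $\bar\tau$ and has weight $a$ there. Then
\[(\tilde H[\p]\ho A_r)^K=(\tilde H[\p]\otimes W)^K .\]
\end{thm}
\begin{proof}
As $W\otimes C_r\to A_r$ is split, we may replace $A_r$ by $W\otimes C_r$. By Corollary \ref{corCC}(2), the left side is a sum of copies of $\rho$. Let $V$ be one of them. We must show that the elements of $V$ are constant as functions on $\mU_r$.

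The inclusion of $V$ is an element of $(\tilde H\ho W\otimes C_r\otimes V^\vee)^{K\times\Gal_L}$ on which $T$ acts by a nonzero scalar. By Corollary \ref{corCC}(1), it comes from a class
\[\tilde\eta\in H^2(X_{K,L},W\otimes C_r\otimes V^\vee).\]
By hypothesis there is a $\mathbf d\in(V\otimes t^aB_\dR^+)^{\Gal_L}$ whose image $\bar{\mathbf d}$ in $V\otimes\Cp(a)$ is nonzero. Pairing $\tilde\eta$ with $\bar{\mathbf d}$ gives a class $\eta\in\HH^2(\bP^\vee,\mR_a)$.

Now invert $T$. By Proposition \ref{propHT} and Lemma \ref{lemHartogs}, the class $\eta$ lifts to the truncation of $\mR_a$ in degrees $\le1$, and there is an exact sequence
\[H^2(\bP^\vee,\omega_0)\to\HH^2(\bP^\vee,\mR_a)\xrightarrow{\ \beta\ }H^1(\bH,\omega_0)\cdot[z].\]
By Lemma \ref{lemU} we have $\mH^0(\gr^a\dR(\mS_W))=\omega_0$. Hence $H^1(\bH,\omega_0)$ injects into $\HH^1(\bH,\gr^a\dR(\mS_W))$. By Proposition \ref{propRes}, the image of $\beta(\eta)$ there is $\res(\overline{\mathrm{ev}}(\eta))$.

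On the other hand, we can pair $\tilde\eta$ with $\mathbf d$ and apply $\res\circ\,\mathrm{ev}$. This lifts $\res(\overline{\mathrm{ev}}(\eta))$ to $\HH^1(\bH,\Fil^a\dR(\mS_W))$, which vanishes after inverting $T$ by Theorem \ref{thmVanish}. So $\beta(\eta)=0$.

It follows that some $T^m\eta$ comes from $H^2(\bP^\vee,\omega_0)$, and hence from the cohomology of $W\otimes\hO(a)$. Pulling back to $\mX_\infty$, we find that
\[\bar{\mathbf d}\in V\otimes\Cp(a)\subset\tilde H\ho W\otimes C_r\ho\Cp(a)\]
is constant on a smaller polydisc, and so on $\mU_r$. Thus the map $V\to\tilde H\ho W\otimes(C_r/L)$ is not injective. It is $\Gal_F$-equivariant and $V$ is irreducible, so it is zero.
\end{proof}

From here on we work at $\tau$. Write $U$ for the open subset of $\mX_K$ corresponding to $\mU_r\subset\bP$.

\begin{prop}\label{propHowe}
There is an injective $\TT^S$-equivariant map
\[\mathrm{cl}:H^0(U,\omega_W)\to H^2(\mX_{K,\Cp},A_r\ho\hO(b+2))^{\Gal_L}.\]
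If $\mathrm{cl}(f)$ comes from $H^2(\mX_{K,\Cp},W\otimes\hO(b+2))$, then $f$ extends to $\mX_K$.
\end{prop}
\begin{proof}
Let $\mathcal Q$ be the tautological quotient bundle of rank two on $\bP$, and put $\mathcal M=\mL\otimes(\Omega^2_\bP)^{-1}$. By the Hodge--Tate filtration and the Kodaira--Spencer isomorphism,
\[\pi^*\mL=\gr^b\mW\otimes\hO(-b),\qquad\pi^*\mathcal M=\omega_W\otimes\hO(-b-2).\]
So $\nu_*\pi^*\mathcal M$ and $R^2\nu_*\pi^*\mL$ are both equal to $\omega_W(-b-2)$.

The diagonal $\Delta$ of $\bP\times\bP$ is the zero locus of a section of $\mathcal Q\boxtimes\mO(1)$. The Koszul complex gives an exact sequence
\begin{equation}\label{eqKoszul}
0\to\mO\boxtimes\mL\to\mathcal Q\boxtimes\mL(1)\to\wedge^2\mathcal Q\boxtimes\mL(2)\to\Delta_*\mathcal M\to0 .
\end{equation}
The bundles $\mL(j)$ with $j\ge0$ have no higher cohomology. Pushing forward to the first factor therefore gives an equivariant $2$-extension of $\mathcal M$ by $W\otimes\mO$. It is nontrivial: under Serre duality $\mathrm{Ext}^2(\mathcal M,W\otimes\mO)=W^\vee\otimes W$, its class is that of the diagonal, namely the identity up to sign.

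An equivariant extension class is the same as its connecting map $\mathcal M\to H^2(\fu^0,W\otimes\mO)=H^2(\fu^0,\mL)$. This is a nonzero map between irreducible homogeneous bundles, so it is an isomorphism. By Theorem \ref{thmSen}, the composite
\[\kappa:\nu_*\pi^*\mathcal M\to R^2\nu_*(W\otimes\hO)\to R^2\nu_*\pi^*\mL\]
is an isomorphism on all of $\mX_{K,\Cp}$.

Now pull the Koszul complex in \eqref{eqKoszul} back to $\mX_\infty\times\mU_r$, and push forward to the first factor. Over a small affinoid perfectoid with ring $R$, either the section vanishes nowhere, or we get the Koszul complex of $s_1-\pi^*s_1$ and $s_2-\pi^*s_2$ in $R\ho C_r$. The latter resolves the rational localization of $R$ defined by $\mU_r$, by two applications of \cite[Lemma 2.8.8]{KL}. We obtain a $2$-extension of $j_*j^*\pi^*\mathcal M$ by $A_r\ho\hO$, where $j$ is the inclusion of $U$. Define $\mathrm{cl}$ to be its connecting map on global sections, twisted by $(b+2)$.

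Over $U$, this extension is the push-out of the previous one along $W\to A_r$. Also over $U$, evaluation at the Hodge--Tate period gives a map $A_r\ho\hO\to\pi^*\mL$ extending $W\otimes\hO\to\pi^*\mL$. It induces
\[H^2(\mX_{K,\Cp},A_r\ho\hO)\to H^0(U_{\Cp},R^2\nu_*\pi^*\mL),\]
and this map sends $\mathrm{cl}(f)$ to $\kappa(f)$. So $\mathrm{cl}$ is injective. A class coming from $W\otimes\hO$ is sent to the restriction of a global section, which proves the last assertion.
\end{proof}

\begin{cor}\label{corMain}
Let $f\in M_W^\dagger$ be a $\TT^S$-eigenform with $\rho_f$ irreducible. Then $f$ is classical if and only if $\rho_f$ is de Rham at $v$.
\end{cor}
\begin{proof}
If $f$ is classical, its eigensystem occurs in $H^2_\dR(X_K,\mW)$. By (F2), $\rho_f$ is then a constituent of $H^2(X_{K,\bar F},W)$, which is de Rham.

Conversely, let $\rho=\rho_f$ be de Rham at $v$, and hence at $\tau$. After enlarging $L$ and shrinking $r$ and $K$, the identity theorem allows us to assume that $f\in H^0(U,\omega_W)[\p]$. By the primitive comparison theorem \cite[Theorem 5.1]{Sch13} and Corollary \ref{corCC}(1), the class $\mathrm{cl}(f)$ gives a nonzero Galois invariant element of
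\[(\tilde H[\p]\ho A_r)^K\ho\Cp(b+2).\]
By Corollary \ref{corCC}(2), $\rho$ has weight $b+2$ at $\tau$.

We transfer this to $\bar\tau$. The Hodge cocharacters at $\tau$ and $\bar\tau$ add up to the central weight cocharacter. Hence $a+b$ is the weight of the Hodge structure $W$. For the same reason, the roots of the Hecke polynomials at two conjugate places of prime norm $\ell$ are inverse to each other, up to the factor $\ell^2$ times the central Hecke operator at $\ell$. That operator acts on $f$ by $\ell^{a+b}$ times a Dirichlet character. By Chebotarev's theorem,
\[\rho^c\cong\rho^\vee\otimes\chi^{-a-b-2}\]
up to a character of finite order. Therefore $\rho$ is de Rham at $\bar\tau$, and has the weight $(a+b+2)-(b+2)=a$ there.

By Theorem \ref{thmAlg}, the image of $\mathrm{cl}(f)$ lies in $(\tilde H\otimes W)^K\otimes\Cp(b+2)$. By Corollary \ref{corCC}(1), some $T^m\mathrm{cl}(f)$ comes from $W\otimes\hO(b+2)$. This class is a nonzero multiple of $\mathrm{cl}(f)$, so $f$ is classical by Proposition \ref{propHowe}.
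\end{proof}

\end{document}
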